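\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=25mm,bottom=30mm,left=30mm,right=30mm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{problem}{Problem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}{\mathrm{av}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Out}{\operatorname{Out}}

\title{\bf Rigidity of free Araki--Woods factors\\ with aperiodic spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

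\begin{document}
\maketitle

\begin{abstract}
In 1997, Shlyakhtenko associated a factor and a state with every orthogonal representation of $\R$. The known classification theorems for these factors require the representation to have eigenvectors. We prove that, for a large class of weakly mixing representations, including many mixing ones, the factor determines the state up to unitary conjugacy. We deduce that the part of any weakly mixing representation lying over a porous subset of $\R$ is, with its multiplicities, an isomorphism invariant of the factor. If the spectral measure is carried by porous sets, the factor remembers the whole representation, and we compute its outer automorphism group. The proof rests on a linearization of Popa's malleable deformation.
\end{abstract}

\section{Introduction}

Two faithful normal states $\varphi,\psi$ on a factor $M$ are \textit{unitarily conjugate} if $\psi=u\varphi u^*$ for a unitary $u\in M$. When $M$ is of type $\rm III_1$ with separable predual, every conjugacy class is dense \cite{CS78}. Haagerup and St\o rmer conjectured that the automorphisms preserving all classes, called \textit{pointwise inner}, are the inner perturbations of modular automorphisms \cite{HS90}. Isono proved this when the bicentralizer is trivial \cite{Is23}, and Houdayer and Marrakchi then showed that it always is \cite{HM26}. This article concerns the opposite question: can a type $\rm III_1$ factor single out \textit{one} class, which every isomorphism must respect?

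This question is a main obstacle to the classification of \textit{free Araki--Woods factors}. To an orthogonal representation $V$ of $\R$, Shlyakhtenko \cite{Sh97} associated a von Neumann algebra $M_V$ with a \textit{free quasi-free state} $\varphi_V$, and he classified these algebras for nontrivial almost periodic $V$. Houdayer, Shlyakhtenko and Vaes \cite{HSV19} proved that $M_V$ determines the pair $(M_V,\varphi_V)$ if $V$ has a nonzero eigenfrequency, and classified a large family on this basis. See \cite{Is26} for $q$-deformations.

Their method starts from a state with nonamenable centralizer. No such state exists if $V$ is \textit{weakly mixing}, that is, has continuous spectral measure \cite[Corollary C]{HSV19}. In that case the factors have been distinguished through Connes' $\tau$ invariant \cite{Co74} and through properties of the continuous core \cite{Sh04,Ho10,Ha18}, and the following problem has remained open.

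\begin{problem}
Let $V$ be weakly mixing. Does $M_V$ determine $\varphi_V$ up to unitary conjugacy? How much of $V$ does it remember?
\end{problem}

We answer these questions under a condition on the small scale structure of the spectral measure. For a finite measure $\nu$ on $\R$, write $\nu_h$ for its translate by $h$. For a real measure $\sigma$ and $T>0$, put
$$\|\sigma\|_T:=\sup\Big\{\int f\,d\sigma \ \Big|\ f\colon\R\to[-1,1]\text{ is $T$-Lipschitz}\Big\}.$$
We call $\nu$ \textit{aperiodic} if
$$\limsup_{T\to\infty}\ \inf_{|h|\ge 1/T}\|\nu_h-\nu\|_T>0 .$$
In words, along some sequence of resolutions, $\nu$ has no visible almost period. A measure $\mu$ is \textit{totally aperiodic} if for every nonzero $\nu\ll\mu$ there is an aperiodic $\nu'\ll\nu$. The vectors with totally aperiodic spectral measure form a subrepresentation of $V$, denoted by $V^\circ$.

A set $E\subset\R$ is \textit{porous} if, for some $c>0$, every interval $I$ of length at most $1$ contains an interval of length $c|I|$ that misses $E$. Every measure carried by countably many porous sets is totally aperiodic. So are some measures whose support is an interval, such as the classical Riesz products. These facts are proved in Appendix \ref{app}.

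Here are our main theorems.

\begin{thmA}\label{thmA}
Let $V$ be weakly mixing, and assume that some aperiodic measure is absolutely continuous with respect to its spectral measure. Let $U$ be any orthogonal representation of $\R$. Then for every isomorphism $\Theta\colon M_V\to M_U$, the state $\varphi_V\circ\Theta^{-1}$ is unitarily conjugate to $\varphi_U$.
\end{thmA}

An orthogonal equivalence $O$ from $V$ to $U$ induces a state preserving isomorphism $\Gamma(O)\colon M_V\to M_U$.

\begin{thmA}\label{thmB}
Let $V$ be weakly mixing.
\begin{enumerate}
\item If $U$ is weakly mixing and $M_U\cong M_V$, then $U^\circ\cong V^\circ$. In particular, for every porous Borel set $E$, the spectral parts of $U$ and $V$ over $E$ are unitarily equivalent.
\item Assume that $V=V^\circ$, and let $U$ be arbitrary. Then $M_U\cong M_V$ if and only if $U\cong V$. Moreover, every isomorphism $M_V\to M_U$ has the form $\Ad(u)\circ\Gamma(O)$.
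\end{enumerate}
\end{thmA}

\begin{corA}\label{corC}
If $V$ is weakly mixing and $V=V^\circ$, then $\Out(M_V)$ is isomorphic to the group of orthogonal operators commuting with $V$. The pointwise inner automorphisms correspond to the subgroup $\{V_s\mid s\in\R\}$.
\end{corA}

For a concrete family, let $\mu_\lambda$ be the Cantor measure given by the law of $\sum_{n\geq0}\pm\lambda^n$, where $0<\lambda<1/2$. It has porous support, and the $\mu_\lambda$ are mutually singular because their dimensions differ. Let $M_{\lambda,m}$ be the factor associated with $\mu_\lambda$ and constant multiplicity $m\in\{1,2,\dots,\infty\}$. By Theorem \ref{thmB}, the $M_{\lambda,m}$ are pairwise nonisomorphic, and none of them arises from a different representation. By Salem's theorem \cite{Sa63}, the representation is mixing unless $1/\lambda$ is a Pisot number. In the mixing case the $\tau$ invariant is the usual topology of $\R$, so it distinguishes none of these factors.

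We do not obtain a classification of all free Araki--Woods factors. An absolutely continuous measure is never aperiodic, and some singular measures also fail the condition. Theorem \ref{thmA} says nothing about representations built only from such measures.

We explain the proof of Theorem \ref{thmA}. As in \cite{HR11,HSV19}, we apply Popa's malleable deformation \cite{Po06,Po07}, and the goal is its uniform convergence on the Connes cocycle between the two states. The usual spectral gap argument obtains this from elements that almost commute with the cocycle. A mixing representation provides no such elements at large times. Instead, we fix a long time window and tune the deformation so that it moves the cocycle by a small but definite amount on this window. We then compute one matrix coefficient to first order in two ways, once with right creation operators and once with left ones. The comparison shows that the frequencies of the displacement are, on average, almost periods of the spectral measure (Lemma \ref{lem-key}). This is the main new point, and it is where aperiodicity gives a contradiction.

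Theorem \ref{thmB} follows by recognizing the one-particle space inside the Fock space. This step is in the spirit of the theorem of Foia\c s and Str\u atil\u a on Gaussian systems \cite{FS68}.

\tableofcontents

\section{Preliminaries}

Hilbert spaces are separable, and inner products are linear in the first variable.

\subsection*{Free Araki--Woods factors}

We regard an orthogonal representation as a unitary group $V_s=e^{\ri sA}$ on a complex Hilbert space $K$, commuting with a conjugation $J$. Thus $JAJ=-A$. Put $K_{[b]}:=1_{[-b,b]}(A)K$. Vectors in $\bigcup_bK_{[b]}$ are said to have \textit{bounded spectrum}. On such vectors, define
$$S:=Je^{A/2},\qquad F:=Je^{-A/2}.$$
These operators commute with $V_s$ and satisfy $\langle F\eta',S\eta\rangle=\langle\eta,\eta'\rangle$.

Let $\ell(\eta)$ and $r(\eta)$ be the left and right creation operators on the full Fock space $\cF(K)$, and set
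\begin{equation}\label{eq-W}
W(\eta):=\ell(\eta)+\ell(S\eta)^*,\qquad W'(\eta):=r(\eta)+r(F\eta)^* .
\end{equation}
The algebra $M_V$ is generated by the $W(\eta)$, and $\varphi_V$ is the vacuum state. We use the following facts from \cite{Sh97}.
\begin{itemize}
\item The vacuum is cyclic and separating. Its modular group is the second quantization of $V$, and its modular conjugation extends $J$.
\item We have $W(\eta)^*=W(S\eta)$, $W'(\eta)\in M_V'$ and $W'(\eta)^*=W'(F\eta)$.
\item If $V$ is weakly mixing, then $M_V$ is a type $\rm III_1$ factor and the centralizer of $\varphi_V$ is $\C$. Otherwise the centralizer is diffuse.
\end{itemize}
We also recall that if a unitary representation of $\R$ has no eigenvectors, then neither does its tensor product with any other one.

\subsection*{The malleable deformation}

Let $U$ act on $H$, and put $M:=M_U$ and $\varphi:=\varphi_U$. Let $\tM:=M_{U\oplus U}$ act on $\cH:=\cF(H\oplus H)$, with modular group $\Delta_0^{\ri s}$ and modular conjugation $J$. We view $M$ as the subalgebra generated by $H\oplus0$, so that $L^2(M)=\cF(H\oplus 0)\subset\cH$. For $x,y\in\tM$ and $\zeta\in\cH$, we write $x\zeta y:=xJy^*J\zeta$.

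Let $\alpha_t$ be the second quantization of the rotation of $H\oplus H$ by the angle $t$, and write $\alpha_t(x):=\alpha_tx\alpha_t^*$. This unitary group normalizes $\tM$ and commutes with $J$ and $\Delta_0^{\ri s}$. Its compression to $L^2(M)$ is the second quantization of $\cos t$, which is self-adjoint.

Cutting off a maximal prefix and a maximal suffix from each word gives two decompositions
\begin{equation}\label{eq-coarse}
\cH\ominus L^2(M)=L^2(M)\otimes\mathcal L\otimes L^2(M),\qquad
\cH=\alpha_{\pi/2}L^2(M)\otimes\mathcal L'\otimes L^2(M).
\end{equation}
In the first, $\mathcal L$ is spanned by the words beginning and ending in $0\oplus H$, and $M$ acts from the left on the first leg. In the second, $\mathcal L'$ is spanned by the empty word and the words beginning in $H\oplus0$ and ending in $0\oplus H$, and $\alpha_{\pi/2}(M)$ acts from the left on the first leg. In both, $M$ acts from the right on the last leg and $\Delta_0^{\ri s}$ acts diagonally.

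\subsection*{Aperiodic measures}

Let $\cB_T$ be the set of functions $f\colon\R\to[-1,1]$ of the form
$$f(r)=\int_{-T}^Te^{\ri\tau r}\check f(\tau)\,d\tau,\qquad \check f\in L^1[-T,T].$$
It is invariant under translations and under $f\mapsto-f$. By Bernstein's inequality, $\|f'\|_\infty\le T$ and $\|f''\|_\infty\le T^2$ for $f\in\cB_T$. Given $0<\theta\le1$, we put
$$h_n:=\frac{n\theta}{T},\qquad I_n:=\Big[h_n-\frac{\theta}{2T},\,h_n+\frac{\theta}{2T}\Big),\qquad n\in\Z .$$

\begin{lem}\label{lem-test}
Let $\nu$ be a compactly supported aperiodic probability measure. There are constants $c,\theta\in(0,1]$ and arbitrarily large $T$ for which one can find $f_n\in\cB_T$, $n\in\Z$, with
$$\Big|\int\big(f_n(r)-f_n(r-h)\big)\,d\nu(r)\Big|\ge c\min(1,T|h|),\qquad h\in I_n .$$
\end{lem}

\begin{proof}
Take $c_0\in(0,1]$ and arbitrarily large $T_0\geq1$ such that $\|\nu_h-\nu\|_{T_0}>c_0$ for all $|h|\ge1/T_0$. Put
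$$d(h):=\sup_{f\in\cB_T}\int\big(f(r)-f(r-h)\big)\,d\nu(r).$$
Cut off a $T_0$-Lipschitz test function outside a large interval, and convolve it with $T\phi(T\,\cdot)$. Here $\phi\geq0$ is a fixed Schwartz function of integral $1$ with Fourier support in $[-1,1]$. This shows that, for $T=C_0T_0$ with $C_0\geq1$ depending only on $c_0$, we have $d(h)\ge c_0/2$ whenever $|h|\ge1/T_0$. Since $d(mh)\le m\,d(h)$ for positive integers $m$, we get
$$d(h)\ge c_1\min(1,T|h|)\quad\text{for all }h,\qquad c_1:=c_0/(4C_0).$$

By translation invariance, $d(1/T)\le T^{-1}\sup_{f\in\cB_T}\int f'd\nu$. Hence some $f_*\in\cB_T$ satisfies $\int f_*'\,d\nu\ge c_1T/2$. Taylor's formula then gives
$$\Big|\int\big(f_*(r)-f_*(r-h)\big)\,d\nu(r)\Big|\ge \frac{c_1T|h|}{4}\qquad\text{for }|h|\le \frac{c_1}{2T}.$$
Put $\theta:=c_1^2/8$, and take $f_n:=f_*$ if $I_n$ lies in this range. For the other $n$ we have $|h_n|\ge c_1/(4T)$, so we can choose $f_n$ for which the integral at $h_n$ is at least $c_1^2/8$. On $I_n$, the integral differs from this value by at most $\theta/2$. Thus $c:=c_1^2/16$ works.
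\end{proof}

\begin{lem}\label{lem-countable}
Let $\nu$ be totally aperiodic and let $\rho$ be a finite measure. Then $\nu_a\perp\rho$ for all but countably many $a\in\R$.
\end{lem}

\begin{proof}
For each exceptional $a$, choose a probability measure $\nu^a\ll\nu$ with $(\nu^a)_a\ll\rho$. The triples $(a,\nu^a,(\nu^a)_a)$ lie in the separable space $\R\times L^1(\nu)\times L^1(\rho)$. If there are uncountably many, one of them is a limit of others. This gives a probability measure $\nu'\ll\nu$ and nonzero $a_n\to0$ such that $\|\nu'_{a_n}-\nu'\|\to0$ in total variation. The same then holds for $g\nu'$ with $g\in C_c(\R)$, and by density for every $\nu''\ll\nu'$. No such $\nu''$ is aperiodic, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thmA}}

We identify $M_V$ with $M=M_U$ through $\Theta$, and keep the notation of the malleable deformation for $U$. Put $\psi:=\varphi_V$, and let $u_s:=[D\psi:D\varphi]_s$ be the Connes cocycle. By uniqueness of the standard form, we identify $\cF(K)$ with $L^2(M)$. We denote the vacuum of $\cF(K)$ by $\xi$. It is cyclic and separating for $\tM$, with modular group
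$$\Delta^{\ri s}=u_s\,Ju_sJ\,\Delta_0^{\ri s},$$
and this group restricts to $V_s$ on $K\subset\cH$.

We extend the creation operators of $\cF(K)$ to $\cH$ by the first decomposition in \eqref{eq-coarse}. Thus $\ell(\eta)$ acts on the first leg and $r(\eta)$ on the last. The formulas \eqref{eq-W} remain valid on $\cH$, with $W(\eta)\in M$ and $W'(\eta)\in\tM'$. Moreover,
\begin{equation}\label{eq-comm}
r(\eta')^*\ell(\eta)=\ell(\eta)r(\eta')^*+\langle\eta,\eta'\rangle P_\xi ,
\end{equation}
where $P_\xi$ is the projection onto $\C\xi$. Define isometries
$$L\colon K\otimes\cH\to\cH,\quad \eta\otimes\zeta\mapsto\ell(\eta)\zeta,\qquad\quad
R\colon \cH\otimes K\to\cH,\quad \zeta\otimes\eta\mapsto r(\eta)\zeta .$$

Let $K_1,\dots,K_k\subset K_{[b]}$ be mutually orthogonal spectral subspaces. We write $L_j,R_j$ for the restrictions of $L,R$ in which $K$ is replaced by $K_j$, and $\bar L_j,\bar R_j$ for those with $JK_j$. For a family of vectors, put $\|\zeta_j\|_\av:=(\frac1k\sum_j\|\zeta_j\|^2)^{1/2}$. Orthogonality of ranges gives
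\begin{equation}\label{eq-av}
\|L_j^*\zeta\|_\av,\ \|R_j^*\zeta\|_\av,\ \|\bar L_j^*\zeta\|_\av,\ \|\bar R_j^*\zeta\|_\av\ \le\ k^{-1/2}\|\zeta\| .
\end{equation}
Below, $C$ denotes a constant that depends only on $b$ and, in Lemma \ref{lem-key}, on $\theta$.

We need three lemmas. The first describes conjugation by a unitary to first order.

\begin{lem}\label{lem-linear}
Let $\eta_j\in K_j$ with $\|\eta_j\|\le1$, and let $w\in\tM$ be a unitary. Then both
$$\|R_j^*(w\eta_jw^*)-w\xi\otimes\eta_j\|_\av\quad\text{and}\quad\|L_j^*(w\eta_jw^*)-\eta_j\otimes\xi w^*\|_\av$$
are at most $C\big(|1-\langle w\xi,\xi\rangle|+k^{-1/4}\big)$.
\end{lem}

\begin{proof}
By symmetry, we only treat the first quantity. Put $x:=w-1$ and $\gamma:=|\langle x\xi,\xi\rangle|$, so that $\|x\xi\|^2\le2\gamma$. We have
$$w\eta_jw^*=\eta_j+W'(\eta_j)x\xi+W(\eta_j)Jx\xi+x\eta_jx^* .$$
By \eqref{eq-av}, the annihilation parts of the two middle terms have $\|\cdot\|_\av$-norm at most $Ck^{-1/2}$. Also,
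$$R_j^*\big(\eta_j+r(\eta_j)x\xi\big)=w\xi\otimes\eta_j .$$
By \eqref{eq-comm},
$$R_j^*\ell(\eta_j)Jx\xi=(\ell(\eta_j)\otimes1)R_j^*Jx\xi+\langle Jx\xi,\xi\rangle\,\xi\otimes\eta_j,$$
and this has $\|\cdot\|_\av$-norm at most $2k^{-1/2}+\gamma$.

For the last term, put $y:=x^*x$. Then
$$\|x\eta_jx^*\|^2=\langle JyJ\eta_j,\,y\eta_j\rangle=\langle W(\eta_j)Jy\xi,\,W'(\eta_j)y\xi\rangle .$$
Expand the right hand side by \eqref{eq-W}. By \eqref{eq-comm}, the term with two creation operators equals
$$\langle r(\eta_j)^*Jy\xi,\,\ell(\eta_j)^*y\xi\rangle+\|\eta_j\|^2\,|\langle y\xi,\xi\rangle|^2 .$$
Every term that contains an annihilation operator has average at most $Ck^{-1/2}$, by \eqref{eq-av}. Since $\langle y\xi,\xi\rangle\le2\gamma$, we obtain $\|x\eta_jx^*\|_\av^2\le4\gamma^2+Ck^{-1/2}$.
\end{proof}

Now fix $t\in\R$, write $\alpha:=\alpha_t$, and put
$$w_s:=\alpha(u_s)u_s^*,\qquad \pi_s:=w_s\Delta^{\ri s}=\alpha(u_s)\,Ju_sJ\,\Delta_0^{\ri s}.$$
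Then $\pi$ is a strongly continuous unitary group, $\pi_s\xi=w_s\xi$, and
\begin{equation}\label{eq-twist}
\alpha\Delta^{\ri s}\zeta=w_s(\Delta^{\ri s}\alpha\zeta)w_s^*,\qquad\zeta\in\cH .
\end{equation}
The same identity holds for $\alpha^*$, with $w_s':=\alpha^{-1}(w_s^*)$ in place of $w_s$. Fix unit vectors $\eta_j\in K_j$ and put
$$\eps:=\max\big\{\|\alpha\zeta-\zeta\|\ \big|\ \zeta\in\{\xi,\eta_1,\dots,\eta_k,F\eta_1,\dots,F\eta_k\}\big\}.$$
Define a linear map $\Psi\colon K_{[b]}\to\cH$ by $\Psi\chi:=\alpha^*W'(\chi)\alpha\xi$. It satisfies $\|\Psi\|\le C$ and $\|\Psi\chi-\alpha^*\chi\|\le C\eps\|\chi\|$.

\begin{lem}\label{lem-errors}
For $s\in\R$, put
\begin{align*}
e_j(s)&:=R_j^*\alpha V_s\eta_j-\pi_s\xi\otimes V_s\eta_j,\\
e_j'(s)&:=\bar L_j^*\Psi V_sF\eta_j-V_sF\eta_j\otimes\alpha^*\pi_s\xi .
\end{align*}
Then $\|e_j(s)\|_\av$ and $\|e_j'(s)\|_\av$ are at most $C(\|\pi_s\xi-\xi\|^2+k^{-1/4}+\eps)$.
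\end{lem}

\begin{proof}
The number $\langle w_s\xi,\xi\rangle=\langle u_s^*\xi,\alpha(u_s^*)\xi\rangle$ is within $\eps$ of $\langle u_s^*\xi,\alpha u_s^*\xi\rangle$. The latter is real, because $u_s^*\xi\in L^2(M)$. Hence
$$|1-\langle w_s\xi,\xi\rangle|\le\tfrac12\|\pi_s\xi-\xi\|^2+\eps .$$
By \eqref{eq-twist}, the vector $\alpha V_s\eta_j$ is within $\eps$ of $w_s(V_s\eta_j)w_s^*$. Lemma \ref{lem-linear} now gives the first estimate.

Similarly, $\Psi V_sF\eta_j$ is within $C\eps$ of $w_s'(V_sF\eta_j)w_s'^*$, and $\langle w_s'\xi,\xi\rangle$ is within $2\eps$ of $\overline{\langle w_s\xi,\xi\rangle}$. Apply Lemma \ref{lem-linear} to $w_s'$ and the subspaces $JK_j$. This gives the second estimate with $\xi w_s'^*$ in place of $\alpha^*\pi_s\xi$.

It remains to compare these two vectors. Taking $\zeta=\xi$ in \eqref{eq-twist}, we find $\|w_s\xi-\xi w_s\|\le2\eps$. Therefore $\xi w_s'^*=\alpha^*((\alpha\xi)w_s)$ is within $3\eps$ of $\alpha^*w_s\xi=\alpha^*\pi_s\xi$.
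\end{proof}

The third lemma is the heart of the proof. Write $\pi_s=e^{\ri sQ}$, and let $\kappa$ be the spectral measure of $\xi$ with respect to $Q$. Let $\nu$ be the average of the spectral measures of $\eta_1,\dots,\eta_k$.

\begin{lem}\label{lem-key}
Let $T>0$, $0<\theta\le1$ and $f_n\in\cB_T$ for $n\in\Z$. Define
$$g(h):=\int\big(f_n(r)-f_n(r-h)\big)\,d\nu(r)\quad\text{for }h\in I_n,\qquad\delta:=\sup_{|s|\le2T}\|\pi_s\xi-\xi\| .$$
Then
$$\Big(\int g^2\,d\kappa\Big)^{1/2}\le C\,(\delta^2+k^{-1/4}+\eps).$$
\end{lem}

\begin{proof}
Let $n$ run over a finite subset of $\Z$. The vectors $\zeta_n:=(g1_{I_n})(Q)\xi$ are mutually orthogonal, and it suffices to bound $Z:=(\sum_n\|\zeta_n\|^2)^{1/2}$. We compute the coefficient
$$\Phi_{j,n}(s,s'):=\langle\alpha V_s\eta_j,\ W'(V_{s'}\eta_j)\zeta_n\rangle$$
in two ways. Expanding $W'$ by \eqref{eq-W}, we get $\Phi=X_1+X_2+X_3$, where
\begin{align*}
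X_1&:=\langle V_{s-s'}\eta_j,\eta_j\rangle\,\langle\pi_s\xi,\zeta_n\rangle,\\
X_2&:=\langle e_j(s),\ \zeta_n\otimes V_{s'}\eta_j\rangle,\\
X_3&:=\langle R(\alpha V_s\eta_j\otimes V_{s'}F\eta_j),\ \zeta_n\rangle .
\end{align*}
On the other hand, $\alpha V_s\eta_j=\alpha(W(V_s\eta_j))\alpha\xi$, and $\alpha(W(V_s\eta_j))$ commutes with $W'(V_{s'}\eta_j)^*$. Hence
$$\Phi_{j,n}(s,s')=\langle W(V_s\eta_j)\Psi V_{s'}F\eta_j,\ \alpha^*\zeta_n\rangle .$$
Expanding $W$ and using $\langle F\eta',S\eta\rangle=\langle\eta,\eta'\rangle$, we get $\Phi=Y_1+Y_2+Y_3$, where
\begin{align*}
Y_1&:=\langle V_{s-s'}\eta_j,\eta_j\rangle\,\langle\pi_{s'}\xi,\zeta_n\rangle,\\
Y_2&:=\langle e_j'(s'),\ SV_s\eta_j\otimes\alpha^*\zeta_n\rangle,\\
Y_3&:=\langle L(V_s\eta_j\otimes\Psi V_{s'}F\eta_j),\ \alpha^*\zeta_n\rangle .
\end{align*}
Note that $X_1$ involves $\pi_s$, while $Y_1$ involves $\pi_{s'}$.

Put
$$p(s):=\frac1T\Big(1-\frac{|s|}T\Big)_+,\qquad q(x):=\int p(s)e^{\ri sx}ds=\Big(\frac{\sin(Tx/2)}{Tx/2}\Big)^2 .$$
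Then $q(x)\ge1/2$ for $|x|\le1/T$, $\frac1{2\pi}\int q=1/T$, and $\sum_nq(x-h_n)^2\le C$ for all $x$. For a family of continuous functions $X=(X_{j,n}(s,s'))$, define
$$\cI(X):=\frac1k\sum_{j,n}\iint p(s)\,e^{-\ri sh_n}\,\check f_n(s-s')\,X_{j,n}(s,s')\,ds\,ds' .$$
We estimate $\cI$ on each term. Write $\beta:=\delta^2+k^{-1/4}+\eps$.

\medskip\noindent\textit{The main terms.} By the spectral theorem,
\begin{align*}
\cI(X_1-Y_1)&=\sum_n\int_{I_n}q(h-h_n)\,g(h)\int\big(f_n(r)-f_n(r-h)\big)\,d\nu(r)\,d\kappa(h)\\
&=\sum_n\int_{I_n}q(h-h_n)\,g(h)^2\,d\kappa(h)\ \ge\ \tfrac12Z^2 .
\end{align*}

\noindent\textit{The term $X_2$.} Integrating in $s'$ gives
$$\cI(X_2)=\frac1k\sum_j\int p(s)\,\Big\langle e_j(s),\ \sum_ne^{\ri sh_n}\zeta_n\otimes f_n(A)V_s\eta_j\Big\rangle\,ds .$$
The vector on the right has norm at most $Z$, because the $\zeta_n$ are orthogonal and $|f_n|\le1$. By Lemma \ref{lem-errors}, $|\cI(X_2)|\le C\beta Z$.

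\medskip\noindent\textit{The term $Y_2$.} Integrating in $s$ gives
$$\cI(Y_2)=\frac1k\sum_j\int\Big\langle e_j'(s'),\ \sum_nS\,G_{n,s'}(A)\eta_j\otimes\alpha^*\zeta_n\Big\rangle\,ds',$$
where
\begin{align*}
G_{n,s'}(r)&:=\int p(s)\check f_n(s-s')e^{\ri s(r-h_n)}ds\\
&\phantom{:}=\frac1{2\pi}\int q(x)\,e^{\ri s'(r-h_n-x)}f_n(r-h_n-x)\,dx .
\end{align*}
The first expression vanishes for $|s'|>2T$, and the second is bounded by $1/T$. So the vector on the right has norm at most $CZ/T$, and Lemma \ref{lem-errors} gives $|\cI(Y_2)|\le C\beta Z$.

\medskip\noindent\textit{The terms $X_3$ and $Y_3$.} Consider the vectors
\begin{align*}
\Xi_{j,n}&:=\iint p(s)e^{-\ri sh_n}\check f_n(s-s')\,V_s\eta_j\otimes V_{s'}F\eta_j\,ds\,ds'\\
&\phantom{:}=q(A\otimes1+1\otimes A-h_n)\,\big(\eta_j\otimes f_n(-A)F\eta_j\big)\ \in K_j\otimes JK_j .
\end{align*}
They satisfy $\sum_n\|\Xi_{j,n}\|^2\le C$ for each $j$. Moreover,
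\begin{align*}
\cI(X_3)&=\frac1k\sum_{j,n}\langle(\alpha\otimes1)\Xi_{j,n},\ \bar R_j^*\zeta_n\rangle,\\
\cI(Y_3)&=\frac1k\sum_{j,n}\langle(1\otimes\Psi)\Xi_{j,n},\ L_j^*\alpha^*\zeta_n\rangle .
\end{align*}
By the Cauchy--Schwarz inequality and \eqref{eq-av}, both have modulus at most $Ck^{-1/2}Z$.

\medskip
Since $X_1-Y_1=Y_2+Y_3-X_2-X_3$, we conclude that $\frac12Z^2\le C\beta Z$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmA}]
We proceed in three steps.

\medskip\noindent\textit{Step 1. There is $t_0>0$ such that $\sup_{s\in\R}\|w_s\xi-\xi\|\le1/2$ for all $0\le t\le t_0$.}

Let $\nu$ be an aperiodic measure as in the hypothesis. Aperiodicity is stable under small changes in total variation. So we may assume that $\nu$ is a probability measure supported in $[-b,b]$. It is continuous, and it is the spectral measure of a unit vector $\eta\in K$. Given $k$, cut $[-b,b]$ into intervals $E_1,\dots,E_k$ of measure $1/k$, and put
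$$K_j:=1_{E_j}(A)K,\qquad\eta_j:=\sqrt k\,1_{E_j}(A)\eta .$$
The average of the spectral measures of the $\eta_j$ is $\nu$, whatever $k$ is.

Take $c,\theta,T$ and $(f_n)_n$ from Lemma \ref{lem-test}. We write $\delta(t,T)$ and $\eps(t)$ to show the dependence on the parameters. For $|s|\le2T$ we have $|e^{\ri sh}-1|\le2\min(1,T|h|)$, so
$$\delta(t,T)^2\le4\int\min(1,T|h|)^2\,d\kappa(h)\le4c^{-2}\int g^2\,d\kappa .$$
By Lemma \ref{lem-key}, there is a constant $C_1\ge1$, independent of $k$, $t$ and $T$, such that
\begin{equation}\label{eq-boot}
\delta(t,T)\le C_1\big(\delta(t,T)^2+k^{-1/4}+\eps(t)\big).
\end{equation}

Put $\delta_0:=1/(4C_1)$. Fix $k$ with $C_1k^{-1/4}\le\delta_0/4$. Then fix $t_0>0$ with $C_1\eps(t)\le\delta_0/4$ for $0\le t\le t_0$. For these $t$, inequality \eqref{eq-boot} excludes the value $\delta(t,T)=\delta_0$. The function $t\mapsto\delta(t,T)$ is continuous and vanishes at $0$, so it stays below $\delta_0$ on $[0,t_0]$. As $T$ can be taken arbitrarily large, Step 1 follows.

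\medskip\noindent\textit{Step 2. The unitary group $\pi^0_s:=u_s\Delta_\varphi^{\ri s}$ on $L^2(M)$ has an eigenvector.}

Suppose not. In the first decomposition of \eqref{eq-coarse}, $\Delta^{\ri s}$ is a tensor product whose first factor is $\pi_s^0$. Hence it has no invariant vector in $\cH\ominus L^2(M)$. Its invariant vectors in $L^2(M)=\cF(K)$ are the multiples of $\xi$. So the only elements of $\tM$ fixed by $\Ad(\Delta^{\ri s})$ are the scalars.

Take $t=\pi/(2m)\le t_0$ with $m$ a positive integer. Let $v\in\tM$ be a $\sigma$-weak cluster point of $\frac1{2N}\int_{-N}^Nw_s\,ds$ as $N\to\infty$. By Step 1, $v\ne0$. By the mean ergodic theorem, $v\xi$ is $\pi$-invariant. With $\sigma_s:=\Ad(\Delta_0^{\ri s})$, this means that
$$\alpha(u_s)\sigma_s(v)=vu_s,\qquad s\in\R .$$
It follows that $v^*v$ and $\alpha^{-1}(vv^*)$ are fixed by $\Ad(\Delta^{\ri s})$. After rescaling, $v$ is therefore a unitary. The unitary $v_m:=\alpha^{m-1}(v)\cdots\alpha(v)v$ satisfies
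$$\alpha_{\pi/2}(u_s)\sigma_s(v_m)=v_mu_s .$$
So $v_m\xi$ is invariant under $\alpha_{\pi/2}(u_s)\,Ju_sJ\,\Delta_0^{\ri s}$. In the second decomposition of \eqref{eq-coarse}, this group is a tensor product whose first factor is equivalent to $\pi^0$. It has no nonzero invariant vector, a contradiction.

\medskip\noindent\textit{Step 3. Conclusion.}

Let $\lambda$ be an eigenfrequency of $\pi^0$. Average $e^{-\ri\lambda s}u_s\sigma_s^\varphi(x)$ over $s$, for an $x\in M$ whose vector in $L^2(M,\varphi)$ is not orthogonal to the eigenspace. We obtain a nonzero $v\in M$ with
$$u_s\sigma^\varphi_s(v)=e^{\ri\lambda s}v,\qquad s\in\R .$$
Then $vv^*\in M_\psi=\C$, so we may assume $vv^*=1$. The projection $e:=v^*v$ lies in $M_\varphi$, and $\Ad(v)$ embeds $eM_\varphi e$ into $M_\psi=\C$. Thus $M_\varphi$ is not diffuse. It follows that $M_\varphi=\C$ and that $v$ is a unitary. Now $u_s=e^{\ri\lambda s}v\sigma_s^\varphi(v^*)$ gives $\psi=e^\lambda v\varphi v^*$. Since both are states, $\lambda=0$.
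\end{proof}

\section{Proofs of Theorem \ref{thmB} and Corollary \ref{corC}}

Write $K^\circ\subset K$ and $H^\circ\subset H$ for the spaces of $V^\circ$ and $U^\circ$. They are closed and invariant under the group and under $J$. Indeed, total aperiodicity passes to countable sums, to absolutely continuous measures, and to reflections.

\begin{lem}\label{lem-primitive}
Let $U$ and $V$ be weakly mixing, and assume that $(M_U,\varphi_U)=(M_V,\varphi_V)$. Identify $\cF(H)$ and $\cF(K)$ as GNS spaces of this state. Then $K^\circ=H^\circ$.
\end{lem}

\begin{proof}
By symmetry, it suffices to show $K^\circ\subset H$. Let $\Delta^{\ri s}$ be the common modular group, and let $S$ be the Tomita operator. Let $\rho$ be a finite symmetric measure representing the spectral type of $\log\Delta$ on the orthogonal complement of the vacuum. It is continuous. We use subscripts to indicate to which Fock structure an operator belongs, and $R$ is the right creation isometry of $\cF(K)$.

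Take $\eta\in K^\circ$ with bounded spectrum and with spectral measure $\nu$. We show that $\eta\perp H^{\otimes n}$ for $n\ge2$. Consider vectors $\chi_1,\dots,\chi_n\in H$ with bounded spectrum, such that $\chi_1$ and $\chi_2$ lie in the spectral subspaces of sets $E_1$ and $E_2$ with $E_1\cap(-E_2)=\emptyset$. Since $U$ has continuous spectrum, the corresponding elementary tensors are total in $H^{\otimes n}$. Put $\chi:=\chi_1$ and $\chi':=\chi_2\otimes\dots\otimes\chi_n$. Then $W_H(\chi)\chi'=\chi\otimes\chi'$, and hence
\begin{align*}
\langle\chi\otimes\chi',\eta\rangle&=\langle\chi',W_H(\chi)^*\eta\rangle=\langle\chi',W_K'(\eta)S\chi\rangle\\
&=\langle R^*\chi',S\chi\otimes\eta\rangle+\langle\chi'\otimes F\eta,R^*S\chi\rangle .
\end{align*}
This identity remains true for $\Delta^{\ri x}\chi$ and $\Delta^{\ri y}\chi'$. Since $R$ intertwines $\Delta^{\ri s}\otimes V_s$ with $\Delta^{\ri s}$, it becomes
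\begin{align*}
\langle\Delta^{\ri x}\chi\otimes\Delta^{\ri y}\chi',\eta\rangle
={}&\langle R^*\chi',\ \Delta^{\ri(x-y)}S\chi\otimes V_{-y}\eta\rangle\\
&+\langle\Delta^{\ri(y-x)}\chi'\otimes V_{-x}F\eta,\ R^*S\chi\rangle .
\end{align*}

As a function of $(x,y)$, each of the three terms is the Fourier transform of a complex measure on $\R^2$. The measure on the left is absolutely continuous with respect to $\rho\otimes\rho$. The first measure on the right is absolutely continuous with respect to
$$\omega:=\int\delta_a\otimes\nu_{-a}\,d\rho(a),$$
and the second with respect to the flip of $\omega$. By Lemma \ref{lem-countable} and the continuity of $\rho$, we have $\nu_{-a}\perp\rho$ for $\rho$-almost every $a$. Disintegrating over the first coordinate, we get $\omega\perp\rho\otimes\rho$, and the same holds for the flip of $\omega$. Therefore the measure on the left vanishes, and $\langle\chi\otimes\chi',\eta\rangle=0$.

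As $\eta$ is also orthogonal to the vacuum, it belongs to $H$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmB}]
(1) There is nothing to prove if $U^\circ$ and $V^\circ$ are both zero. Otherwise we may assume $V^\circ\ne0$. By Theorem \ref{thmA}, there is a state preserving isomorphism. By Lemma \ref{lem-primitive}, its GNS unitary maps $K^\circ$ onto $H^\circ$. This unitary intertwines the modular groups and the modular conjugations, so $V^\circ\cong U^\circ$. By Proposition \ref{prop-examples}, the spectral subspaces of a porous set are contained in $K^\circ$ and $H^\circ$. This gives the last assertion.

(2) Let $\Theta\colon M_V\to M_U$ be an isomorphism. By Theorem \ref{thmA}, we may assume after an inner perturbation that $\Theta$ preserves the states. Then $\varphi_U$ has trivial centralizer, so $U$ is weakly mixing. By Lemma \ref{lem-primitive}, the GNS unitary restricts to an isometry $O\colon K\to H$ that intertwines the representations and the conjugations.

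We have $\Theta(W(\eta))=W(O\eta)$, because both operators send the vacuum to $O\eta$. Since $\Theta$ is onto, $\cF(OK)=\cF(H)$. Thus $O$ is onto and $\Theta=\Gamma(O)$. Conversely, $U\cong V$ clearly implies $M_U\cong M_V$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{corC}]
By Theorem \ref{thmB}(2), the homomorphism $O\mapsto\Gamma(O)$ maps the orthogonal commutant of $V$ onto $\Out(M_V)$. If $\Gamma(O)=\Ad(u)$, then $u$ lies in the centralizer of $\varphi_V$, so $u$ is a scalar and $O=1$.

By \cite[Corollary B]{Is23} and \cite[Theorem C]{HM26}, the pointwise inner automorphisms of a type $\rm III_1$ factor with separable predual are the inner perturbations of modular automorphisms. Since $\sigma_s^{\varphi_V}=\Gamma(V_s)$, the second assertion follows.
\end{proof}

\appendix
\section{Examples of aperiodic measures}\label{app}

\begin{prop}\label{prop-examples}
A probability measure $\nu$ on $\R$ is aperiodic in each of the following cases.
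\begin{enumerate}
\item It is carried by a porous set.
\item There is an increasing sequence $s_n\to\infty$ of positive numbers with $\sup_ns_{n+1}/s_n<\infty$ and $\liminf_n|\widehat\nu(s_n)|>0$.
\end{enumerate}
Consequently, the following measures are totally aperiodic: every finite measure carried by countably many porous sets, and the Riesz products $\prod_{n\ge1}(1+a\cos3^nr)\,dr$ on $[-\pi,\pi]$, where $0<a\le1$.
\end{prop}

\begin{proof}
We use repeatedly that $\|\nu_{mh}-\nu\|_T\le m\|\nu_h-\nu\|_T$ for positive integers $m$.

We first dispose of large shifts. Choose $b$ with $\nu([-b,b])\ge3/4$. If $m|h|\ge2b+1$, a cutoff function shows that $\|\nu_{mh}-\nu\|_1\ge1/2$. Hence, for each $h_0>0$, the quantity $\|\nu_h-\nu\|_T$ is bounded away from zero on $\{|h|\ge h_0,\ T\ge1\}$. It remains to treat $1/T\le|h|\le h_0$ for one small $h_0$.

(1) Let $\nu$ be carried by a set $E$ with porosity constant $c$. Fix an integer $N\ge3/c$ and let $1/T\le|h|\le1/N$. For every $r$, the interval between $r$ and $r+Nh$ contains an interval of length $3|h|$ that misses $E$. So one of the points $r+mh$, $1\le m\le N$, is at distance at least $|h|$ from $E$. The function $f:=\min(1,T\operatorname{dist}(\cdot,E))$ therefore satisfies
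$$\int f\,d\nu=0,\qquad\sum_{m=1}^N\int f\,d\nu_{mh}\ge1 .$$
It follows that $\|\nu_h-\nu\|_T\ge N^{-2}$.

(2) Let $s_{n+1}/s_n\le q$. For small $h$ with $|h|\geq1/T$, choose $n$ with $1/q\le s_n|h|\le1$. Then $s_n\le T$. Testing against $\cos(s_nr)$ and $\sin(s_nr)$ gives
$$2\|\nu_h-\nu\|_T\ge|e^{\ri s_nh}-1|\,|\widehat\nu(s_n)|,$$
and the right hand side is bounded away from zero.

The assertion on porous sets follows from (1). A normalized Riesz product $\mu$ satisfies $\widehat\mu(3^n+m)\to\frac a2\widehat\mu(m)$ for every integer $m$. By density of trigonometric polynomials in $L^1(\mu)$, we get $\widehat\nu(3^n)\to a/2$ for every probability measure $\nu\ll\mu$. So (2) applies.
\end{proof}

\end{document}
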